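\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{para}{}[section]
\theoremstyle{plain}
\newtheorem{thm}[para]{Theorem}
\newtheorem{prop}[para]{Proposition}
\newtheorem{lem}[para]{Lemma}
\newtheorem{cor}[para]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ut}{\underline{t}}
\newcommand{\bo}{\overline{\omega}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

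\title[$p$-adic distribution of special cycles]{On the $p$-adic distribution of special cycles on unitary Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be an arbitrary subvariety of a compact unitary Shimura variety of signature $(n-1,1)$, $n\geq 3$, with good reduction at $p$. We prove that the intersections of $Y$ with any number of Kudla--Rapoport divisors of growing degree equidistribute in the Berkovich space of $Y$. The limit is a mixed Monge--Amp\`ere measure of semipositive metrics on the Hodge line bundle, which we give explicitly in terms of representation densities. These metrics differ from the metric of the integral model only over the supersingular locus. The main tool is a $p$-adic zero estimate for special homomorphisms.
\end{abstract}

\maketitle

\section{Introduction}

\noindent\textbf{Motivation.}
The special cycles of Kudla and Rapoport (\cite{KR1}, \cite{KR2}) are the loci in a unitary Shimura variety where the universal abelian variety receives homomorphisms from a fixed CM abelian variety. Along the supersingular locus they are glued from cycles on a Rapoport--Zink space, and a single local cycle is by now well understood. Vandenbergen \cite{Va} located its reduced locus in the Bruhat--Tits building and showed that it is connected. Li and Zhang \cite{LZ} proved that its intersection number is the derivative of a representation density. A global special cycle of large degree, however, has a great many local branches, and these results do not say where they lie.

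Over $\C$ the answer is known. Kudla and Millson \cite{KM} control the cohomology classes of special cycles, and Tayou \cite{Ta} and Tayou--Tholozan \cite{TT} show that Hodge loci of the expected dimension equidistribute with respect to Chern forms. Over $\C_p$ such loci are nowhere dense, by Maulik--Poonen \cite{MP}, and the question has to be asked in the Berkovich space. For CM points on the modular curve it was answered by Herrero, Menares and Rivera-Letelier (\cite{HMR1}, \cite{HMR2}): they either converge to the Gauss point or distribute over the supersingular discs. Disegni \cite{Di} studied CM points on Shimura curves by intersection theory on integral models. I know of no result for Shimura varieties of higher dimension.

In this paper we determine the $p$-adic limit for intersections of special divisors, in every codimension and on every subvariety.

\medskip
\noindent\textbf{Main results.}
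Let $E$ be a CM field with maximal real subfield $F\neq\Q$, let $p$ be a prime unramified in $E$, and let $n\geq 3$. Let $O$ be the valuation ring of $\C_p$. We work on a connected unitary Shimura variety $X$ over $\C_p$ of signature $(n-1,1)$ at one place $\varphi_0:E\to\C_p$ and definite at the others. It has a smooth projective model $\cX$ over $O$, a universal abelian scheme $A$, and an ample Hodge line bundle $\omega$. (See Section 2.) Degrees are taken with respect to $\omega$.

Let $A_0$ be the auxiliary CM abelian scheme. The \emph{special homomorphisms} $x\in\Hom_{O_E}(A_0,A)$ carry a totally positive definite hermitian form $h$. For totally positive $t\in O_F$, the special divisor $Z(t)\to X$ classifies those with $h(x,x)=t$. We call $t$ \emph{admissible} if $Z(t)\neq\emptyset$, and we write $|t|:=\mathrm{Nm}_{F/\Q}(t)$.

Let $Y\subseteq X$ be an integral closed subvariety of dimension $d$, let $1\leq m\leq d$, and let $\ut=(t_1,\dots,t_m)$. Take the components of the expected dimension $d-m$ of
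\[ Y\times_XZ(t_1)\times_X\dots\times_XZ(t_m), \]
with their intersection multiplicities, and push them forward to $Y$. We denote the resulting cycle by $Y(\ut)$. Let $\bo$ be $\omega$ with the metric $\|\cdot\|$ defined by $\cX$. If $Y(\ut)\neq 0$, we obtain a probability measure
\[ \mu_{Y,\ut}:=\frac{1}{\deg Y(\ut)}\;c_1(\bo)^{d-m}\big|_{Y(\ut)} \]
on the Berkovich space $Y^\an$. For $m=d$ it is the average of the Dirac measures at the intersection points.

We now describe the limit. For $\xi\in X^\an$ and $r>0$, let $M_r(\xi)$ be the lattice of special homomorphisms of $A_\xi$ modulo $p^r$. Let $L$ be the hermitian lattice which uniformizes $X$ over $\C$. For $\tau\in O_F\otimes\Z_p$, let $\delta(M,\tau)$ be the $p$-adic density with which a lattice $M$ of rank $n$ represents $\tau$ (see \ref{dens}). We put $\delta(M,\tau)=0$ if $M$ has smaller rank. Set
\[ g_\tau(\xi):=\frac{1}{\delta(L,\tau)}\int_0^\infty\delta(M_r(\xi),\tau)\,dr,\qquad
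\bo_\tau:=\big(\omega,\ p^{\,g_\tau}\|\cdot\|\big). \]
The function $g_\tau$ depends only on the ideal generated by $\tau$. It vanishes outside the \emph{supersingular tube} $X^{\mathrm{ss}}\subseteq X^\an$, by which we mean the set of points where the reduction of $A$ is $O_E$-linearly isogenous to $A_0^n$. On the tube, one should think of $g_\tau$ as the integral of the Green functions of the local cycles $\cZ(x)$ over the $p$-adic sphere $h(x,x)=\tau$.

\begin{thm}\label{thmA}
For every $\tau\in O_F\otimes\Z_p$, the function $g_\tau$ is continuous on $X^\an$, and $\bo_\tau$ is semipositive.
\end{thm}

\begin{thm}\label{thmB}
Let $Y\subseteq X$ be any integral closed subvariety of dimension $d$, and let $1\leq m\leq d$. Let $\ut$ run through a sequence of $m$-tuples of admissible elements with $|t_i|\to\infty$ and $t_i\to\tau_i$ in $O_F\otimes\Z_p$ for each $i$. Then $Y(\ut)$ is eventually nonzero, and $\mu_{Y,\ut}$ converges weakly to
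\[ \mu_{Y,\underline\tau}:=\frac{1}{\deg Y}\;c_1(\bo_{\tau_1})\cdots c_1(\bo_{\tau_m})\,c_1(\bo)^{d-m}\big|_Y. \]
\end{thm}

There is no hypothesis on the reduction of $Y$, on its monodromy, or on the relative sizes of the $t_i$. The $p$-adic condition on the $t_i$ always holds along a subsequence, so the theorem lists all limit measures. For $Y=X$ and $m=n-1$ it describes a distribution of CM points.

Let $\mu_Y:=c_1(\bo)^d|_Y/\deg Y$. This is a finite sum of point masses, lying over the generic points of the special fibre of the closure of $Y$ in $\cX$. If that fibre is integral, it is the Dirac measure at the Gauss point.

\begin{cor}\label{corC}
\begin{enumerate}
\item If $Y^\an$ does not meet $X^{\mathrm{ss}}$, then $\mu_{Y,\underline\tau}=\mu_Y$. This applies to every $Y$ if the place of $F$ induced by $\varphi_0$ splits in $E$.
\item In general, the restriction of $\mu_{Y,\underline\tau}$ to the complement of $X^{\mathrm{ss}}$ is at most $\mu_Y$. In particular it has finite support.
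\item If $m=d$ and all $\tau_i=0$, then $X^{\mathrm{ss}}$ has positive limit mass if and only if it meets $Y^\an$.
\end{enumerate}
\end{cor}

Note that $Y(\ut)$ is a sum over all fundamental matrices $T$ with diagonal $\ut$. For $m>1$ we do not treat a single $T$. Nor do we treat primes of bad reduction of $X$, or the non-compact case $F=\Q$.

The proof cuts with one divisor at a time. The Green function of $Z(t)$ at $\xi$ is the sum, over all $x$ of norm $t$, of the depth to which $x$ lifts at $\xi$. If the depths are truncated, a count of lattice vectors shows that the normalized Green function is uniformly close to $g_t$. This gives Theorem \ref{thmA}. The lattices $M_r$, and the comparison of their densities with Eisenstein coefficients, are taken from \cite{MST} and \cite{SSTT}.

The difficulty is to remove the truncation. After the first step, the Green function has to be evaluated at the Shilov points of $Y(t_1,\dots,t_{i-1})$. These move with $\ut$, and a few homomorphisms might lift very far there. Our zero estimate (Prop.\ \ref{zero}) shows that the depth is at most logarithmic in the $|t_j|$. It combines the Ax--Schanuel theorem \cite{MPT}, used on jets in the spirit of \cite{BKU}, with a bound for wild ramification of the kind found by Dwork and Robba \cite{DR}.

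\medskip
\noindent\textbf{Structure.}
Section 2 defines the moduli space, and Section 3 recalls non-archimedean metrics and measures. Section 4 treats the local equations and the numerical class of a special divisor. In Section 5 we count special homomorphisms, and in Section 6 we prove Theorem \ref{thmA}. Section 7 shows that special cycles meet $Y$ properly over a fixed open subset. Section 8 contains the zero estimate, and Section 9 the proofs of Theorem \ref{thmB} and Corollary \ref{corC}.

\section{Basic definitions}

In this section we fix notation. We refer to \cite{KR2} and \cite{RSZ} for the moduli spaces.

\begin{para}
We fix an isomorphism $\C_p\cong\C$, normalize valuations by $v(p)=1$, and put $\nu:=[F:\Q]$. Constants $C$ and implied constants depend only on $X$ unless we say otherwise.

Let $\Phi$ be a CM type with $\varphi_0\notin\Phi$. Let $A_0$ be an abelian scheme over $O$ with CM by $O_E$ of type $\Phi$ and a polarization $\lambda_0$. Consider abelian schemes $A$ over $O$-schemes with an $O_E$-action, a polarization $\lambda$ of fixed degree, and a full level structure of a fixed level $\geq 3$ prime to $p$. Both polarizations have degree prime to $p$ and induce complex conjugation on $O_E$. We require $\Lie(A)_\varphi$ to have rank $1$ for $\varphi=\varphi_0$, rank $n-1$ for $\varphi=\overline\varphi_0$, and $n$ times the rank of $\Lie(A_0)_\varphi$ otherwise. The moduli scheme is smooth of relative dimension $n-1$, and projective since $F\neq\Q$. Let $\cX$ be a connected component and $X$ its generic fibre.

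For special homomorphisms $x,y$ put $y^\dagger:=\deg(\lambda_0)\lambda_0^{-1}y^\vee\lambda$ and $h(x,y):=y^\dagger x\in O_E$. The scheme $\cZ(t)$ of pairs $(A,x)$ with $h(x,x)=t$ is finite and unramified over $\cX$. Its generic fibre is $Z(t)$.
\end{para}

\begin{para}\label{deRham}
Define vector bundles on $\cX$ of ranks $n$ and $1$ by
\[ H:=\Hom\big(H_1^{\mathrm{dR}}(A_0)_{\varphi_0},H_1^{\mathrm{dR}}(A)_{\varphi_0}\big),\qquad
\omega^{-1}:=\Hom\big(H_1^{\mathrm{dR}}(A_0)_{\varphi_0},\Lie(A)_{\varphi_0}\big). \]
There is a surjection $\kappa:H\to\omega^{-1}$, and $H$ carries the Gauss--Manin connection $\nabla$. Over any base, a special homomorphism $x$ gives a horizontal section of $H$ killed by $\kappa$, and $x^\dagger$ gives a linear form on $H$. The value of $y^\dagger$ on $x$ is $\varphi_0(h(x,y))$. The bundle $\omega$ is ample, since $\omega^2$ is numerically equivalent to $\det\Lie(A)^{-1}$.
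\end{para}

\begin{para}
We have $X(\C)=\Gamma\backslash\D$. Here $L=\Hom_{O_E}(H_1(A_0,\Z),H_1(A,\Z))$ at a base point, $\Gamma\subseteq U(L)$ is a congruence subgroup, and $\D$ is the ball of negative lines in $V_\C:=V\otimes_{E,\varphi_0}\C$, where $V:=L\otimes\Q$. The horizontal sections of $H$ on $\D$ form the space $V_\C$, and the kernel of $\kappa$ at $z$ is $z^\perp$. The branches of $Z(t)$ are the hyperplanes $\{z\perp x\}$, for $x\in L$ of norm $t$. The lattice $L_p:=L\otimes\Z_p$ is self-dual.
\end{para}

\begin{para}
Let $\xi\in X^\an$, and let $K$ be a complete algebraically closed extension of the completed residue field $\mathcal H(\xi)$. Then $\xi$ gives an abelian scheme $A_\xi$ over $O_K$. Let $M(\xi)$ be the lattice of special homomorphisms of its special fibre. It has rank $\leq n$, with equality exactly on $X^{\mathrm{ss}}$. For $x\in M(\xi)$ put
\[ \ord_\xi(x):=\sup\{r\in\Q_{>0}\mid x\text{ lifts to }O_K/p^r\}\in(0,\infty], \]
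and let $M_r(\xi):=\{x\mid\ord_\xi(x)\geq r\}$.

For a totally definite hermitian lattice $M$, let $N(M,t)$ be the number of vectors of norm $t$. Let $I(M):=[M_p^\sharp:M_p]$ be the index of $M_p$ in its dual.
\end{para}

\section{Metrics and measures}

In this section we recall the facts that we need on the measures of Chambert-Loir \cite{CL}.

\begin{para}
Let $Y$ be an integral projective variety over $\C_p$. For a function $\phi$ on $Y^\an$, let $\cO(\phi)$ be the trivial bundle with $\|1\|=p^{-\phi}$. A \emph{model metric} is one defined by a $\Q$-line bundle on a projective model $\cY$, and $\phi$ is a \emph{model function} if $\cO(\phi)$ has a model metric. A model metric is \emph{semipositive} if its bundle is nef on the special fibre. Uniform limits of such metrics are also called semipositive.

Model functions are dense in $C^0(Y^\an)$ and closed under $\max$ \cite{Gu}. Every model-metrized bundle is a quotient of two ample ones with semipositive model metrics. If $\overline L\otimes\cO(\phi)$ and $\overline L\otimes\cO(\phi')$ are semipositive, then so is $\overline L\otimes\cO(\max(\phi,\phi'))$ \cite{GM}.
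\end{para}

\begin{para}\label{facts}
Let $W\subseteq Y$ be integral of dimension $e$. Given $e$ metrized line bundles, each a quotient of semipositive ones, there is a signed measure $c_1(\overline L_1)\cdots c_1(\overline L_e)|_W$ on $W^\an$ of total mass $L_1\cdots L_e\cdot W$. It is symmetric and multilinear, may be computed on the normalization of $W$, and extends linearly to cycles. For semipositive metrics it is positive, and it is weakly continuous under uniform convergence of such metrics. Moreover:

\smallskip
(1) Suppose that the metrics come from line bundles on $\cY$. Then the measure depends only on their numerical classes on the special fibre. It is supported on finitely many points, each of which reduces to the generic point of an $e$-dimensional subvariety of the special fibre.

(2) Let $\beta$ be a product of $e-1$ Chern classes of model metrics, $\phi$ a model function, and $s$ a nonzero section on $W$ of a model-metrized bundle $\overline L$. Then
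\[ \int_{\dv s}\phi\,\beta=\int_W\phi\;c_1(\overline L)\,\beta+\int_W\log_p\|s\|\;c_1(\cO(\phi))\,\beta. \]
This is the commutativity of intersection with Cartier divisors on a model \cite{Gu}. In particular, $\int_W\psi\,c_1(\cO(\phi))\beta=\int_W\phi\,c_1(\cO(\psi))\beta$ for every model function $\psi$.

(3) The restriction of the measure to an open set depends only on the restrictions of the metrics to that set \cite{CD}.

(4) Proper Zariski closed subsets of $W$ have measure zero (\cite{CT}, \cite{GH}).

(5) If two semipositive metrics on an ample $L$ have the same measure $c_1(\overline L)^e|_W$, then their quotient is constant on $W^\an$ \cite{YZ}.
\end{para}

\section{Special divisors}

In this section we collect the local and the numerical properties of $\cZ(t)$. The first lemma is well known; compare \cite{KR1} and \cite{Ho}.

\begin{lem}\label{local}
\'Etale locally on $\cX$, the scheme $\cZ(t)$ is a finite disjoint union of effective Cartier divisors $\dv(f_x)$, its \emph{branches}. The normal bundle of each branch is canonically isomorphic to $\omega^{-1}$. The branches through the reduction of $\xi$ correspond to the $x\in M(\xi)$ of norm $t$, and $\ord_\xi(x)=v(f_x(\xi))$.
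\end{lem}

\begin{proof}
A finite unramified morphism is \'etale locally a disjoint union of closed immersions. Let $J$ be the ideal of one of them. By Grothendieck--Messing theory, the obstruction to lifting $x$ modulo $J^2$ is a map $\omega\to J/J^2$. It is surjective, because $V(J)$ is the largest subscheme to which $x$ lifts. Hence $J$ is locally principal. It is nonzero, because $Z(t)$ is a divisor. So $J$ is invertible and the map is an isomorphism on $V(J)$. The last assertion restates the definitions.
\end{proof}

We also write $\cZ(t)$ for the Cartier divisor $\sum_x\dv(f_x)$ on $\cX$.

\begin{lem}\label{lattices}
Let $\xi\in X^\an$.
\begin{enumerate}
\item If $M=M_r(\xi)$ has rank $n$, then $M_\ell\cong L_\ell$ for all $\ell\neq p$, and $I(M)\geq p^r$.
\item If a nonzero integer multiple of $x\in M(\xi)$ lifts to $O_K$ but $x$ does not, then $\ord_\xi(x)\leq 1$.
\end{enumerate}
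\end{lem}

\begin{proof}
(1) A homomorphism which kills $A_0[\ell]$ is divisible by $\ell$. So $M_\ell$ is saturated in $\Hom_{O_E}(T_\ell A_0,T_\ell A)\cong L_\ell$, and it has the same rank.

Next let $x_1,\dots,x_n\in M$ be a basis of $M_p$, with fundamental matrix $T$. For rational $r'\leq r$, their classes modulo $p^{r'}$ lie in $\ker\kappa$, a summand of $H$ of rank $n-1$. Thus $\varphi_0(\det T)\equiv 0$ modulo $p^{r'}$, and $I(M)\geq p^{r'}$.

(2) Suppose that $y$ lifts $ax$ and that $x$ lifts modulo $p^r$ for some $r>1$. Then $y$ maps $A_0[a](O_K)$ into the kernel of $A_\xi(O_K)\to A_\xi(O_K/p^r)$, which is torsion-free. So $y$ is divisible by $a$, and $y/a$ lifts $x$.
\end{proof}

\begin{para}\label{eis}
Let $M$ be $L$ or a totally definite hermitian lattice of rank $n$, viewed as a quadratic lattice over $O_F$. Let $\mathsf r$ be the Weil representation. Since $n\geq 3$, there is a holomorphic Hilbert Eisenstein series $E_M$ of parallel weight $n$ whose constant terms are given by the function $g\mapsto(\mathsf r(g)1_{\widehat M})(0)$ on $SL_2(\mathbb A_{F,f})$. Its $t$-th coefficient is
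\begin{equation}\label{coeff}
a_M(t)=c_\infty\,|t|^{n-1}\prod_{w\nmid\infty}\gamma_w(M)\,\delta_w(M,t).
\end{equation}
Here $c_\infty\neq 0$ depends only on $n$ and $F$, the $\gamma_w$ are Weil indices, of absolute value $1$, and the $\delta_w$ are the local densities for the self-dual measures. We use two classical results.

(a) If $M$ is definite, then $E_M$ is a convex combination of the theta series of the quadratic lattices in the genus of $M$ \cite{We}.

(b) The series $-c_1(\omega)+\sum_t[Z(t)]q^t$ is a Hilbert modular form of weight $n$ with values in $H^2(X(\C),\C)$. At all cusps it has the same constant terms as $-c_1(\omega)E_L$ (\cite{KM}, \cite{Ku}).
\end{para}

\begin{prop}\label{class}
Put $c(t):=\deg Z(t)/\deg X$. Then $c(t)=-a_L(t)+O(|t|^{n/2})$, and $c(t)\asymp|t|^{n-1}$ for admissible $t$. The two classes
\[ C|t|^{n/2}\,\omega\pm\big(\cZ(t)-c(t)\,\omega\big) \]
are nef on both fibres of $\cX$.
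\end{prop}

\begin{proof}
By (b), the classes $[Z(t)]+a_L(t)c_1(\omega)$ are the coefficients of a cusp form. By Hecke's bound they are $O(|t|^{n/2})$. For a fixed quadratic lattice of rank $\geq 5$, the product of the local densities lies between two positive constants on the set of locally represented $t$. As $n/2<n-1$, this gives the claims on $c(t)$. The last claim follows because $\omega$ is ample and because numerical classes specialize linearly, $\cX$ being smooth and proper.
\end{proof}

\section{Counting special homomorphisms}

In this section we estimate $N(M,t)$ uniformly in $M$. Let $\mathcal M$ be the class of integral, totally positive definite hermitian $O_E$-lattices $M$ which either have rank $<n$, or have rank $n$ and satisfy $M_\ell\cong L_\ell$ for all $\ell\neq p$. By Lemma \ref{lattices} it contains every $M_r(\xi)$.

\begin{para}\label{dens}
For $M$ of rank $n$, give $M_p$ the volume $I(M)^{-1/2}$, and put
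\[ \delta(M,\tau):=\prod_{w\mid p}\delta_w(M,\tau)=\lim_{k\to\infty}p^{k\nu}\,\mathrm{vol}\{x\in M_p\mid h(x,x)\equiv\tau\bmod p^k\}. \]
\end{para}

\begin{lem}\label{density}
The functions $\tau\mapsto\delta(M,\tau)$, for $M$ integral of rank $n$, are equicontinuous, and $\delta(M,\tau)\ll I(M)^{-1/2n}$. Moreover $\delta(M,0)>0$ and $\delta(L,\tau)\gg 1$.
\end{lem}

\begin{proof}
Let $w\mid p$ have residue cardinality $q$. The lattice $M_w$ has an orthogonal basis, whose norms have valuations $a_1\leq\dots\leq a_n$. For an unramified additive character $\chi$,
\[ \delta_w(M,\tau)=\int_{F_w}\chi(-b\tau)\int_{M_w}\chi(b\,h(x,x))\,dx\,db. \]
The inner integral is a product of Gauss integrals, of absolute value $\prod_i\min(q^{-a_i},|b|_w^{-1})$. This is at most $q^{-a_n}\min(1,|b|_w^{-1})^{n-1}$, which is integrable because $n\geq 3$. Since $[M_w^\sharp:M_w]\leq q^{2na_n}$, the first two claims follow. The others follow from Hensel's lemma and compactness, as $M_w$ is isotropic and $L_w$ represents every element of $O_{F_w}$ primitively.
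\end{proof}

\begin{prop}\label{count}
There is $\eta>0$ such that, for all $M\in\mathcal M$ and all admissible $t$,
\[ \frac{N(M,t)}{c(t)}=\frac{\delta(M,t)}{\delta(L,t)}+O(|t|^{-\eta}). \]
\end{prop}

\begin{proof}
First let $M$ have rank $k$ with $1\leq k<n$. Multiplying $t$ by the square of a unit, we may assume that all its conjugates are $\asymp|t|^{1/\nu}$. The vectors of norm $t$ then lie on a product of $\nu$ spheres of dimension $2k-1$ and radius $\asymp|t|^{1/2\nu}$. By integrality their mutual distances are $\geq 1$. Hence $N(M,t)\ll|t|^{k-1/2}\leq|t|^{n-3/2}$, which suffices.

Now let $M$ have rank $n$, and write $I=I(M)$. We claim that
\begin{equation}\label{hecke}
N(M,t)=a_M(t)+O(I^{2n\nu}|t|^{n/2}).
\end{equation}
By Hecke's argument it is enough to bound $\theta_M-E_M$, as a function on $SL_2(F)\backslash SL_2(\mathbb A_F)$, by $O(I^{2n\nu})$. By \ref{eis}(a), it is enough to prove this bound, on a Siegel set, for the non-constant part of $\theta_{M'}$, with $M'$ in the genus of $M$.

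Write a point of the Siegel set as $u\cdot\mathrm{diag}(y,y^{-1})\cdot g$. Here $u$ is unipotent, $y\gg 1$ is real, and $g$ lies in a fixed compact set. We may take the component of $g$ at $p$ in $SL_2(O_F\otimes\Z_p)$. Then $\mathsf r(g_f)1_{\widehat{M}'}$ is uniformly bounded and supported in $(aI)^{-1}\widehat{M}'$, for a fixed integer $a$. Distinct rational vectors in this support have distance $\geq(aI)^{-1}$. So the non-constant part is
\[ \ll y^{n\nu}\sum_{x\neq 0}\exp(-c'y^2\|x\|^2)\ll I^{2n\nu} \]
for some fixed $c'>0$. This proves \eqref{hecke}.

We have $a_M(t)\geq 0$, and the factors of \eqref{coeff} for $M$ and $L$ agree away from $p$. Thus $a_M(t)=|a_L(t)|\,\delta(M,t)/\delta(L,t)$. Together with Prop.\ \ref{class}, this proves the assertion, with error $O(|t|^{-1/4})$, when $I\ll|t|^{1/8n\nu}$.

If $I$ is larger, we enlarge $M$ at $p$ through integral lattices, in steps of bounded index. Maximal lattices have bounded $I$, so we reach some $M'\supseteq M$ in $\mathcal M$ with $I(M')\asymp|t|^{1/8n\nu}$. By the case just treated and Lemma \ref{density}, both $N(M,t)/c(t)\leq N(M',t)/c(t)$ and $\delta(M,t)$ are $O(|t|^{-\eta})$, with $\eta=1/(16n^2\nu)$.
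\end{proof}

\section{The limit metrics}

In this section we prove Theorem \ref{thmA}.

\begin{para}
For an integer $R\geq 1$, the \emph{truncated Green function} of $\cZ(t)$ is
\[ G_t^R(\xi):=\sum_{x\in M(\xi),\ h(x,x)=t}\min(\ord_\xi(x),R)=\int_0^RN(M_r(\xi),t)\,dr. \]
Lemmas \ref{lattices}(1) and \ref{density} give $\delta(M_r(\xi),\tau)\ll p^{-r/2n}$. So the integral defining $g_\tau$ converges. By equicontinuity, $g_t\to g_\tau$ uniformly when $t\to\tau$. By Prop.\ \ref{count},
\begin{equation}\label{trunc}
\sup_{X^\an}\Big|\frac{G_t^R}{c(t)}-g_t\Big|\ll R\,|t|^{-\eta}+p^{-R/2n}.
\end{equation}

The ideals $\prod_x(f_x,p^R)$, formed from the branches of $\cZ(t)$, descend to an ideal on $\cX$. Let $\cX'$ be its blow-up and $\mathcal E$ the exceptional Cartier divisor. Then $G_t^R$ is the model function defined by $\mathcal E$.
\end{para}

\begin{lem}\label{nef}
Let $\rho:=\sup_\xi N(M_R(\xi),t)$. Then $\cZ(t)-\mathcal E+\rho\,\omega$ is nef on the special fibre of $\cX'$.
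\end{lem}

\begin{proof}
A factor of an invertible ideal is invertible. So, \'etale locally on $\cX'$, each ideal $(f_x,p^R)$ defines a Cartier divisor $\mathcal E_x$, and $\cZ(t)-\mathcal E$ is the sum of the effective divisors $\mathcal D_x:=\dv(f_x)-\mathcal E_x$. Along $\mathcal D_x$, the ideal $(f_x,p^R)$ is generated by $p^R$. Lemma \ref{local} therefore gives a canonical isomorphism $\cO(\mathcal D_x)|_{\mathcal D_x}\cong\omega^{-1}$.

Let $B$ be the normalization of a curve in the special fibre. Locally on $B$, some of the $\mathcal D_x$ contain $B$, and their number $\rho_B$ is constant. The others cut out an effective divisor. Thus $(\cZ(t)-\mathcal E)\cdot B\geq-\rho_B\,\omega\cdot B$. If $\xi$ reduces to a point of $B$, the branches containing $B$ have $\ord_\xi(x)>R$. Hence $\rho_B\leq\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Since $L$ is dense in $L_p$, there are admissible $t$ with $|t|\to\infty$ and $t\to\tau$. Take $R=\lceil\log|t|\rceil$. By Prop.\ \ref{count}, the number $\rho$ of Lemma \ref{nef} is $o(c(t))$. By that lemma and Prop.\ \ref{class}, there are rational numbers $c'(t)\sim c(t)$ such that $c'(t)\omega-\mathcal E$ is nef on the special fibre. So $\psi_t:=G_t^R/c'(t)$ is a model function for which $\bo\otimes\cO(-\psi_t)$ is semipositive. By \eqref{trunc}, $\psi_t\to g_\tau$ uniformly. Finally, $\bo_\tau=\bo\otimes\cO(-g_\tau)$.
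\end{proof}

\section{Proper intersections}

From now on we fix $Y$, and constants may depend on it. In this section we find a dense open subset of $Y$ on which all special cycles meet $Y$ properly, with bounded order of contact.

\begin{para}\label{hull}
Choose a totally geodesic subvariety of $X$ of minimal dimension containing $Y$. Its normalization is $X_0=\Gamma_0\backslash\D_0$. Here $\D_0$ is the ball of negative lines in a subspace $V_0\subseteq V_\C$, and $\Gamma_0$ is its stabilizer in $\Gamma$. The locus where $X_0\to X$ is not injective is a union of smaller totally geodesic subvarieties. So a smooth dense open $Y'\subseteq Y$ embeds into $X_0$, and it lies in no proper totally geodesic subvariety of $X_0$. (If $X_0=X$, then $E'=E$ and $\pr=\mathrm{id}$ in what follows.)

The group $\Gamma_0$ is cocompact on $\D_0$. By Borel density it acts irreducibly on $V_0$, with unbounded image, whereas $V_0^\perp$ is definite. Hence the algebra $B:=\End_{E[\Gamma_0]}(V)$ preserves $V_0$ and $V_0^\perp$ and acts on $V_0$ by scalars. Its elements therefore respect the Hodge structures over $\D_0$, so they are quasi-endomorphisms of $A$ over $X_0$.

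The algebra $B$ is stable under the Rosati involution, hence semisimple, and $B\otimes_{E,\varphi_0}\C=\C\times\End_{\Gamma_0}(V_0^\perp)$. So the simple factor of $B$ which acts on $V_0$ is a CM field $E'\supseteq E$, acting through an embedding $\sigma$. The orthogonal projection $\pr:V_\C\to V_0$ is the idempotent of $E'\otimes_{E,\varphi_0}\overline\Q$ attached to $\sigma$. It is a horizontal endomorphism of $H$ over $X_0$, with $\kappa\circ\pr=\kappa$.

The remaining factors of $B$ cut out an $E$-subspace of $V$ orthogonal to $V_0$. Thus $A$ is isogenous over $X_0$ to a product of a power of $A_0$ and an abelian scheme $A'$ with $E'$-action. For a special homomorphism $x$, let $x'$ be its component in $\Hom_{O_E}(A_0,A')\otimes\Q$. On this $E'$-vector space we have $h=\tr_{E'/E}h'$, with $h'$ hermitian and totally positive definite. We call $x_1,\dots,x_i$ \emph{independent} if $x_1',\dots,x_i'$ are linearly independent over $E'$. For $x_j\in L$, this means that the $\pr(x_j)$ are linearly independent over $\C$.
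\end{para}

\begin{para}
Let $1\leq i\leq d$ and $e=d-i+1$. For $y\in Y'(\C)$ and an $i$-dimensional subspace $U\subseteq\pr(H_y)$, let $R_{y,U}$ be the quotient of $\widehat\cO_{Y,y}$ by the functions $\kappa(\tilde u)$. Here $\tilde u$ is the horizontal section through $u\in U$.

Let $T=(T_1,\dots,T_e)$. A surjection $R_{y,U}\to\C[T]/(T)^{k+1}$ exists if and only if there are a closed immersion $\iota:\Spec\C[T]/(T)^{k+1}\to Y'$ at $y$ and sections $u_1,\dots,u_i$ of $\iota^*H$ such that the $\pr(u_j(0))$ form a basis of $U$ and
\begin{equation}\label{jets}
\nabla_{\partial/\partial T_a}u_j\equiv 0\bmod(T)^k,\qquad\kappa(u_j)\equiv 0\bmod(T)^{k+1}\qquad\text{for all }a,j.
\end{equation}
\end{para}

\begin{lem}\label{open}
There are an integer $k\geq 1$ and a dense open $Y^\circ\subseteq Y'$ such that no such surjection exists, for any $y\in Y^\circ(\C)$, any $i$ and any $U$. In particular $\dim R_{y,U}\leq d-i$ for $y\in Y^\circ(\C)$.
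\end{lem}

\begin{proof}
Fix $i$. By \eqref{jets}, the pairs $(y,U)$ which admit a surjection of order $k$ form a constructible subset $P_k$ of a Grassmann bundle over $Y'$. The $P_k$ decrease with $k$. Suppose that they all have dense image in $Y'$.

A totally geodesic subvariety of $X_0$ of positive dimension is determined by a finitely generated subgroup of $\Gamma_0$. So there are only countably many. As $\C$ is uncountable, we can choose $y$ in the image of every $P_k$ and outside all the proper ones. For the same reason, the fibres of the $P_k$ over $y$ have a common point $U$. The Hilbert--Samuel function shows that $\dim R_{y,U}\geq e>d-i$.

Let $\D_U\subseteq\D_0$ be the linear subspace orthogonal to $U$; it has codimension $i$. Let $Q\subseteq\D_0\times X_0$ be the product of $\D_U$ with the closure of $Y'$. We have shown that $Q$ meets the graph of $\D_0\to X_0$, at a point over $y$, in a component of dimension greater than $d-i=\dim Q-\dim X_0$. The Ax--Schanuel theorem (\cite{MPT}, Thm.\ 1.1) says that such a component projects into a proper weakly special, that is, totally geodesic, subvariety of $X_0$. This subvariety has positive dimension and contains $y$, a contradiction.

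So some $P_k$ has non-dense image, which gives $k$ and $Y^\circ$. For the last claim, apply this at a smooth point of a component of dimension $>d-i$.
\end{proof}

\begin{para}\label{star}
Let $W\subseteq X$ be integral of positive dimension. We define an effective cycle $Z(t)\star W$ by discarding improper intersections. \'Etale locally, it is the sum of the cycles $\dv(f_x|_{W'})$, over all components $W'$ of $W$ and all branches with $f_x|_{W'}\neq 0$. We extend $\star$ linearly to cycles.

Let $M(W)$ be the lattice of special homomorphisms at a geometric generic point of $W$. Its rank is less than $n$. The number of discarded branches is $\rho_W:=N(M(W),t)$, which is $O(c(t)|t|^{-\eta})$ by Prop.\ \ref{count}.

By Lemma \ref{local}, the line bundle of each discarded branch restricts isometrically to $\bo^{-1}$. Hence the normalization of $W$ carries a section $s$ of $\cO(Z(t))\otimes\omega^{\rho_W}$ whose divisor pushes forward to $Z(t)\star W$. At points $\xi$ over the generic point of $W$, its norm for the model metric is given by
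\begin{equation}\label{green}
-\log_p\|s\|(\xi)=G_t^{\mathrm{fin}}(\xi):=\sum_{h(x,x)=t,\ \ord_\xi(x)<\infty}\ord_\xi(x).
\end{equation}
By Prop.\ \ref{class} we have, uniformly in $W$,
\begin{equation}\label{degree}
\deg(Z(t)\star W)=(1+O(|t|^{-\eta}))\,c(t)\deg W.
\end{equation}
\end{para}

\begin{lem}\label{compare}
Put $Y_0:=Y$ and $Y_i:=Z(t_i)\star Y_{i-1}$. Then $Y(\ut)\leq Y_m$, with equality over $Y^\circ$. If a component $W$ of $Y_i$ meets $Y^\circ$, then $M(W)$ contains independent elements of norms $t_1,\dots,t_i$.
\end{lem}

\begin{proof}
Locally, $Y_i$ is a sum of terms indexed by tuples of branches $(x_1,\dots,x_i)$. Near the generic point of a component of $Y\cap V(f_{x_1},\dots,f_{x_m})$ of dimension $d-m$, all partial intersections are proper. So the component occurs in the corresponding term with its intersection multiplicity. This gives the inequality.

Now work over $Y^\circ$, in the complex uniformization. If $\pr(x_j)$ lies in the span of the preceding ones, then $f_{x_j}$ vanishes on the preceding partial intersection. Such a tuple contributes neither to $Y_m$ nor to $Y(\ut)$. If the tuple is independent, all partial intersections are proper by Lemma \ref{open}, so nothing is discarded. Both remaining claims follow.
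\end{proof}

\section{A zero estimate}

In this section we bound the depth to which a special homomorphism can lift at a Shilov point of a subvariety of $Y$. We first show that such a point spreads out to a polydisc whose radius is at least a constant divided by the degree.

\begin{lem}\label{taylor}
Let $K_0$ be the completion of $\C_p(z_1,\dots,z_e)$ for the Gauss norm. Let $K_1/K_0$ be an extension of degree $D$, and let $K_2/K_1$ be finite and unramified. Write $O_j$ for the valuation ring of $K_j$. Then there is a homomorphism of $O$-algebras $\theta:O_2\to O_2[[T_1,\dots,T_e]]$ with
\[ \theta(f)\equiv f\bmod(T),\qquad\theta(z_a)=z_a+pD\,T_a. \]
\end{lem}

\begin{proof}
The commuting derivations $\partial_a=\partial/\partial z_a$ preserve $O_0$ and extend uniquely to $K_2$. It suffices to show that $D\partial_a$ preserves $O_2$. Indeed, $p^{|\alpha|}/\alpha!$ is $p$-integral, so we can then take the Taylor series
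\[ \theta(f):=\sum_\alpha\frac{p^{|\alpha|}}{\alpha!}(D\partial)^\alpha(f)\,T^\alpha. \]

The field $K_0$ is stable, by the theorem of Grauert and Remmert (\cite{BGR}, 5.3.2 and 3.6.2), and its value group is divisible. So $K_1$ has the same value group, and $O_1$ is finite free over $O_0$. The dual $O_1^*$ of $O_1$ for the trace form is then a finitely generated fractional ideal, so it equals $\gamma^{-1}O_1$ for some $\gamma\in O$. Since $\tr(\gamma^{-1})=D/\gamma$ is integral, $DO_1^*\subseteq O_1$.

Let $(b_j)$ and $(b_j^*)$ be dual bases of $O_1$ and $O_1^*$. The element $\sum b_j\otimes Db_j^*$ of $O_1\otimes_{O_0}O_1$ annihilates the ideal of the diagonal, and multiplication maps it to $D$. Hence $D$ kills $\Omega_{O_1/O_0}$. As $O_2$ is \'etale over $O_1$, it also kills $\Omega_{O_2/O_0}$. Thus, for $f\in O_2$, the form $D\,df\in\Omega_{O_2/O}$ is an $O_2$-linear combination of differentials of elements of $O_0$. It follows that $D\partial_af\in O_2$.
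\end{proof}

\begin{prop}\label{zero}
Let $\cY$ be a projective model of $Y$ with a morphism to $\cX$ extending the inclusion, and let $\cK\subseteq(Y^\circ)^\an$ be compact. There is a constant $C=C(\cY,\cK)$ with the following property.

Let $1\leq i\leq d$, and let $W\subseteq Y$ be integral of dimension $e=d-i+1$. Let $\xi\in W^\an\cap\cK$ reduce to the generic point of an $e$-dimensional subvariety of the special fibre of $\cY$. Let $x_1,\dots,x_{i-1}\in M(W)$ be independent, and let $x_i\in M(\xi)$ have $\ord_\xi(x_i)<\infty$. Then, with $t_j:=h(x_j,x_j)$,
\[ \ord_\xi(x_i)\leq C\Big(1+\log\deg W+\sum_{j\leq i}\log|t_j|\Big). \]
\end{prop}

\begin{proof}
The point $\xi$ lies over the generic point of $W$. So $x_1,\dots,x_{i-1}$ may be viewed as elements of $M(\xi)$ which lift to $O_K$. The isogeny decomposition of \ref{hull} extends over $O_K$.

Suppose first that $x_1,\dots,x_i$ are not independent. Then $x_i'$ is an $E'$-linear combination of the other $x_j'$, so it lifts as a quasi-homomorphism. The component of $x_i$ in the power of $A_0$ always lifts. By Lemma \ref{lattices}(2), $\ord_\xi(x_i)\leq 1$. We may therefore assume that $x_1,\dots,x_i$ are independent.

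\smallskip
\emph{Step 1: A determinant.} Choose an integer $a_0\neq 0$ such that $\pi:=a_0\,\pr$ is a combination of endomorphisms of $A|_{X_0}$ whose coefficients are algebraic integers. In de Rham homology, $x_l^\dagger\pi x_j=a_0\,\sigma(h'(x_j',x_l'))$. Let $\Delta$ be the determinant of this $i\times i$ matrix.

By independence, $\det(h'(x_j',x_l'))$ is totally positive. It lies in a fixed fractional ideal, because $h(bx_j,x_l)\in O_E$ for every endomorphism $b\in E'$. The conjugates of $h'(x_j',x_j')$ are bounded by the corresponding conjugates of $t_j$. By Hadamard's inequality, the norm of the determinant is bounded by a fixed power of $\prod|t_j|$. Hence
\begin{equation}\label{gram}
v(\Delta)\ll 1+\sum_{j\leq i}\log|t_j|.
\end{equation}

\smallskip
\emph{Step 2: The Nullstellensatz.} Cover $\cY$ by finitely many affine charts $\Spec S$ on which $H$ and $\omega$ are trivial, each the non-vanishing locus of a section of an ample bundle. Take a chart containing the reduction of $\xi$, and fix generators $z_1,z_2,\dots$ of $S$ over $O$. Fix finitely many $f\in S$ whose common zero set in the generic fibre is the complement of $Y^\circ$. Replacing them by multiples of powers, we may assume that the matrices $f\pi$ have entries in $S$. By compactness of $\cK$, one of them satisfies $v(f(\xi))\ll 1$.

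Let $k$ be as in Lemma \ref{open}. Consider the affine $O$-scheme of tuples $(\iota,u_1,\dots,u_i)$, where $\iota$ is a $k$-jet in $e$ variables of a map to $\Spec S$ and the $u_j$ are sections of $\iota^*H$. Let $\mathfrak a$ be the ideal generated by the coefficients of the equations \eqref{jets}. Let $\Delta_1$ be an $e\times e$ minor of the matrix $(\partial z_b/\partial T_a)(0)$. Let $\Delta_2$ be an $i\times i$ minor of the matrix with columns $f\pi u_j(0)$.

By Lemma \ref{open}, the function $f(\iota(0))\Delta_1\Delta_2$ vanishes at all $\C_p$-points of $V(\mathfrak a)$. So there is an integer $N$ with
\begin{equation}\label{null}
\big(p\,f(\iota(0))\,\Delta_1\Delta_2\big)^N\in\mathfrak a.
\end{equation}
Only finitely many choices are involved, so one $N$ serves for all of them.

\smallskip
\emph{Step 3: An approximate solution.} By the assumption on $\xi$, we may number the generators so that $z_1,\dots,z_e$ have algebraically independent reductions at $\xi$. They define a generically finite map from an open subset of $W$ to $\mathbb A^e$, which sends $\xi$ to the Gauss point. The $z_a$ are quotients of sections of a fixed ample bundle, so this map has degree $\ll\deg W$. Hence $K_1:=\mathcal H(\xi)$ has degree $D\ll\deg W$ over the field $K_0$ of Lemma \ref{taylor}.

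Put $r:=\ord_\xi(x_i)$. The schemes $\cZ(t_j)$ are finite and unramified over $\cX$. So there is a finite unramified extension $K_2/K_1$ such that all the $x_j$ are defined over $O_2/p^r$. Define
\[ \iota:\Spec O_2[[T]]\overset{\theta}{\longrightarrow}\Spec O_2\overset{\xi}{\longrightarrow}\Spec S. \]
Pulling the $x_j$ back along $\theta$ gives special homomorphisms of $\iota^*A$ over $O_2[[T]]/p^r$. By \ref{deRham}, their classes in $\iota^*H/p^r$ are horizontal and killed by $\kappa$. Lift these classes arbitrarily to sections $u_j$ of $\iota^*H$. At the resulting $O_2$-point of the scheme of Step 2, every element of $\mathfrak a$ has valuation $\geq r$.

At this point, the minor $\Delta_1$ for $z_1,\dots,z_e$ equals $(pD)^e$, and $v(D)\leq\log_pD$. If $v(\Delta)\geq r$, we are done by \eqref{gram}. Otherwise, the Cauchy--Binet formula for $\det(x_l^\dagger\pi x_j)$ modulo $p^r$ gives a minor with $v(\Delta_2)\leq i\,v(f(\xi))+v(\Delta)$. Now \eqref{null} yields
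\[ r\leq N\big(1+(i+1)\,v(f(\xi))+e(1+\log_pD)+v(\Delta)\big). \]
Together with \eqref{gram}, this proves the proposition.
\end{proof}

\section{Intersections of special cycles}

We can now prove Theorem \ref{thmB} and Corollary \ref{corC}.

\begin{para}
The statement of the theorem is symmetric in the $t_i$. Splitting the sequence into finitely many subsequences, we may therefore assume $|t_1|\leq\dots\leq|t_m|$. Let $Y_i$ be the cycles of Lemma \ref{compare}, and put $n_i:=c(t_1)\cdots c(t_i)$. By \eqref{degree},
\begin{equation}\label{mass}
\deg Y_i/n_i\longrightarrow\deg Y.
\end{equation}

Fix a model function $\phi$ on $Y^\an$ whose support $\cK$ is contained in $(Y^\circ)^\an$, and fix $\varepsilon>0$. By the proof of Theorem \ref{thmA}, there are model functions $\psi_j$ with $|\psi_j-g_{\tau_j}|\leq\varepsilon$ such that $\bo_j:=\bo\otimes\cO(-\psi_j)$ is semipositive. Put
\[ \beta_i:=c_1(\bo_{i+1})\cdots c_1(\bo_m)\,c_1(\bo)^{d-m}. \]
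Choose a model $\cY\to\cX$ of $Y$ on which $\phi$ and all $\psi_j$ are defined. None of these choices depends on $\ut$.
\end{para}

\begin{lem}[Recursion step]\label{step}
For $1\leq i\leq m$ and every component $W$ of $Y_{i-1}$,
\[ \Big|\frac{1}{c(t_i)}\int_{Z(t_i)\star W}\phi\,\beta_i-\int_W\phi\,\beta_{i-1}\Big|\leq(C_\phi\,\varepsilon+o(1))\deg W. \]
Here $C_\phi$ depends only on $\phi$, and $o(1)$ tends to zero along the sequence, uniformly in $W$.
\end{lem}

\begin{proof}
If $W$ does not meet $Y^\circ$, both integrals vanish. So assume that it does, and write $t=t_i$. By \ref{facts}(2), applied to the section $s$ of \ref{star},
\[ \int_{Z(t)\star W}\phi\,\beta_i=\int_W\phi\;c_1\big(\cO(\cZ(t))\otimes\omega^{\rho_W}\big)\beta_i-\int_WG_t^{\mathrm{fin}}\,c_1(\cO(\phi))\,\beta_i. \]
By Prop.\ \ref{class} and the bound on $\rho_W$, the first term on the right is
\[ c(t)\Big(\int_W\phi\;c_1(\bo)\beta_i+o(1)\deg W\Big). \]

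Consider the signed measure $c_1(\cO(\phi))\beta_i|_W$. Writing $\cO(\phi)$ as a quotient of two semipositive bundles, we see that its total variation is at most $C_\phi\deg W$. By \ref{facts}(1) and (3), every point $\xi$ of its support satisfies the hypotheses of Prop.\ \ref{zero}. Lemma \ref{compare} provides the elements $x_1,\dots,x_{i-1}$.

By \eqref{mass} and the ordering of the $t_j$, we have $\log\deg W\ll\log|t|$. So there is an integer $R\asymp\log|t|$, independent of $W$ and $\xi$, which bounds every term of the sum \eqref{green}. At these points, therefore,
\[ G_t^{\mathrm{fin}}=G_t^R-R\rho_W. \]
By \eqref{trunc}, $G_t^{\mathrm{fin}}/c(t)=g_{\tau_i}+o(1)$ there. We may thus replace $G_t^{\mathrm{fin}}/c(t)$ by $\psi_i$, at the cost of the stated error. Finally, \ref{facts}(2) gives
\[ \int_W\phi\;c_1(\bo)\beta_i-\int_W\psi_i\,c_1(\cO(\phi))\beta_i=\int_W\phi\;c_1(\bo_i)\beta_i=\int_W\phi\,\beta_{i-1}.\qedhere \]
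\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Sum Lemma \ref{step} over the components of $Y_{i-1}$ and then over $i$. Using \eqref{mass}, we get
\[ \limsup\Big|\frac{1}{n_m}\int_{Y_m}\phi\;c_1(\bo)^{d-m}-\int_Y\phi\,\beta_0\Big|\leq m\,C_\phi\,\varepsilon\deg Y. \]
By Lemma \ref{compare}, we may replace $Y_m$ by $Y(\ut)$. As $\varepsilon\to 0$, the measure $\beta_0|_Y$ tends to $\lambda:=\deg Y\cdot\mu_{Y,\underline\tau}$. So the measures
\[ \lambda_{\ut}:=n_m^{-1}\,c_1(\bo)^{d-m}\big|_{Y(\ut)} \]
satisfy $\int\phi\,d\lambda_{\ut}\to\int\phi\,d\lambda$.

Let $u\geq 0$ be continuous with compact support in $(Y^\circ)^\an$. If $\phi'$ is a model function within a rational $\varepsilon'$ of $u$, then $\max(\phi'-\varepsilon',0)$ is a model function within $2\varepsilon'$ of $u$, with support in that of $u$. Hence every weak limit point of the $\lambda_{\ut}$ agrees with $\lambda$ on $(Y^\circ)^\an$.

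By Lemma \ref{compare} and \eqref{mass}, a limit point has total mass at most $\deg Y$. By \ref{facts}(4), the measure $\lambda$ already gives mass $\deg Y$ to $(Y^\circ)^\an$. So every limit point equals $\lambda$. In particular $\deg Y(\ut)\sim n_m\deg Y$, and $\mu_{Y,\ut}\to\mu_{Y,\underline\tau}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
(1) The functions $g_\tau$ vanish outside $X^{\mathrm{ss}}$, which gives the first claim. Suppose that the prime $\mathfrak p$ of $E$ induced by $\varphi_0$ differs from $\overline{\mathfrak p}$. The signature condition gives $\dim A[\mathfrak p^\infty]=n\dim A_0[\mathfrak p^\infty]+1$. So $X^{\mathrm{ss}}$ is empty.

(2) For rational $\varepsilon>0$, replace each $g_{\tau_j}$ by $\min(g_{\tau_j},\varepsilon)$. The metrics remain semipositive, and we obtain a probability measure $\mu^\varepsilon$. By \ref{facts}(3), it agrees with $\mu_{Y,\underline\tau}$ on the open set where all $g_{\tau_j}<\varepsilon$. This set contains the complement of $X^{\mathrm{ss}}$. So $\mu^\varepsilon$ dominates the restriction in question, and $\mu^\varepsilon\to\mu_Y$ as $\varepsilon\to 0$.

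(3) The condition is clearly necessary, and it is sufficient if $Y^\an\subseteq X^{\mathrm{ss}}$. Suppose that $Y^\an$ meets both $X^{\mathrm{ss}}$ and its complement. We have $M_r(\xi)=M(\xi)$ for small $r$, so Lemma \ref{density} shows that $g_0>0$ exactly on $X^{\mathrm{ss}}$. Thus $g_0$ is not constant on $Y^\an$, and $\mu_{Y,\underline\tau}\neq\mu_Y$ by \ref{facts}(5). If $X^{\mathrm{ss}}$ had mass zero, (2) would force these two probability measures to be equal.
\end{proof}

\end{document}
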